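\documentclass[oneside,a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\mathrm{vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A STABLE CLASSIFICATION OF COLLAPSING MAPS WITH RICCI CURVATURE BOUNDED BELOW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A manifold that collapses to a smooth manifold $N$ with local bounded Ricci covering geometry is a fiber bundle over $N$. We determine, up to a product with a sphere, which maps occur when only the lower Ricci bound is kept. A map $f:M\to N$ is realized by a collapse of $M\times S^q$ for large $q$ if and only if its homotopy fiber is connected and has finitely generated, virtually nilpotent fundamental group. The main tool is a construction in codimension two. It shows, for example, that every closed $2$-connected Riemannian $k$-manifold with $k\ge 6$ and $\Ric>K$ is a limit of metrics on $S^{k+2}$ with $\Ric>K$.
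\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Two general results describe the topology of a manifold that collapses with Ricci curvature bounded below. The first is a fibration theorem. It is due to Fukaya \cite{Fu1} for bounded sectional curvature and to Yamaguchi \cite{Ya} for a lower sectional curvature bound. Huang proved the following Ricci version. We write GHA for Gromov--Hausdorff approximation, and $\widetilde{\vol}(B_1(x))$ for the volume of the unit ball about a lift of $x$ in the universal cover of $B_1(x)$.

\begin{theorem}[\cite{Hu}]\label{Fibration}
Let closed $n$-manifolds $M_i$ converge to a closed Riemannian manifold $N$. Assume $\Ric_{M_i}\ge-(n-1)$ and $\widetilde{\vol}(B_1(x))\ge v>0$ for all $x\in M_i$. Then for large $i$ there are smooth fiber bundle maps $M_i\to N$ which are $\delta_i$-GHAs, with $\delta_i\to0$.
\end{theorem}

The fibers are infra-nilmanifolds \cite{Ro}. Anderson's examples \cite{An} show that the volume condition cannot be dropped. The second result, the generalized Margulis lemma, needs no such condition.

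\begin{theorem}[\cite{KW}; {\cite[Appendix A]{NZ}} for the rank]\label{Margulis}
There is $\epsilon=\epsilon(n)>0$ such that, for a complete $n$-manifold with $\Ric>-(n-1)$, the image of $\pi_1(B_\epsilon(x))\to\pi_1(B_2(x))$ is finitely generated and virtually nilpotent. If also $d_{GH}(B_2(x),B_2(0^k))<\epsilon$, where $0^k\in\R^k$, then its rank is at most $n-k$.
\end{theorem}

The purpose of this paper is to find out what is left of Theorem \ref{Fibration} under the Ricci bound alone. Throughout, maps are continuous, and $M$ and $N$ are closed connected smooth manifolds, with a given Riemannian metric on $N$.

\begin{definition}
A map $f:M\to N$ is \emph{$K$-collapsible} if for every $\delta>0$ there are a metric on $M$ with $\Ric>K$ and a $\delta$-GHA $M\to N$ homotopic to $f$. It is \emph{collapsible} if it is $K$-collapsible for some $K\in\R$.
\end{definition}

Let $F_f$ be the homotopy fiber of $f$, and let $f_q:M\times S^q\to N$ be the projection to $M$ followed by $f$. Our first main result gives a complete answer after this stabilization.

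\begin{theorem}\label{Main}
For a map $f:M\to N$ the following are equivalent.

(\ref{Main}.1) $f_q$ is collapsible for some $q\ge2$.

(\ref{Main}.2) $f_q$ is collapsible for all large $q$.

(\ref{Main}.3) $F_f$ is connected, and $\pi_1(F_f)$ is finitely generated and virtually nilpotent.

\noindent Suppose that these hold and $\Ric_N>K$. Then $f_q$ is $K$-collapsible for all large $q$ in each of the following cases.

(\ref{Main}.4) $\pi_1(F_f)$ is finite.

(\ref{Main}.5) $K<0$, and a finite index subgroup of $\pi_1(M)$ acts nilpotently on $\pi_1(F_f)$.

\noindent The threshold for $q$ does not depend on $K$ or on the metric of $N$.
\end{theorem}

Condition (\ref{Main}.3) says exactly that $\pi_1(M)\to\pi_1(N)$ is onto with finitely generated, virtually nilpotent kernel, and that the cokernel of $\pi_2(M)\to\pi_2(N)$ is a finitely generated abelian group. So, stably, a lower Ricci bound imposes no further condition on higher homotopy groups, cohomology, characteristic classes or smooth structures. In particular, every map between simply connected manifolds occurs, even a constant one.

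\begin{remark}
Without a curvature bound, surjectivity on $\pi_1$ already makes $N$ a limit of metrics on $M$ when $\dim M\ge3$, by Ferry and Okun \cite{FO}. Theorem \ref{Main} is a Ricci counterpart of their result. The condition on $\pi_2$ is a real restriction. For $k\ge4$, the generator $S^1\to(S^1\times S^{k-1})\#(S^2\times S^{k-2})$ is an isomorphism on $\pi_1$, but it violates (\ref{Main}.3).
\end{remark}

The necessity of (\ref{Main}.3) follows rather quickly from Theorem \ref{Margulis}. The substance of Theorem \ref{Main} is the converse. It rests on our second main result, for which two extra dimensions are enough.

\begin{theorem}\label{Domain}
Assume $\Ric_N>K$. Let $W\subset N$ be a compact smooth domain such that $N$ is obtained from $W$ by attaching handles of index at least $3$. Then for every $q\ge2$ the map
$$\partial(W\times D^{q+1})\longrightarrow W\subset N$$
is $K$-collapsible.
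\end{theorem}

We give two applications. The first concerns almost nonnegative Ricci curvature. The second determines, up to two dimensions, which spheres collapse to a given manifold.

\begin{corollary}\label{Nonneg}
Assume $\Ric_N\ge0$. For large $q$, the map $f_q$ is $K$-collapsible for every $K<0$ if and only if $\pi_1(M)$ is virtually nilpotent and $\pi_1(M)\to\pi_1(N)$ is onto.
\end{corollary}

\begin{corollary}\label{Spheres}
Let $N$ be simply connected of dimension $k\ge6$, with $H_2(N;\Z)\cong\Z^b$ and $\Ric_N>K$. If $b>0$, assume $K<0$.

(\ref{Spheres}.1) For $n\ge k+b+2$, $N$ is a limit of metrics on the standard $S^n$ with $\Ric>K$.

(\ref{Spheres}.2) For $n<k+b$, $N$ is not a limit of metrics on $S^n$ with any uniform lower Ricci bound.
\end{corollary}

\begin{remark}
The closest earlier constructions are the surgeries of Sha--Yang \cite{SY} and Anderson \cite{An}, and the examples of Hupp--Naber--Wang \cite{HNW} and Zhou \cite{Zh}. The last two modify $N\times S^2$ over small balls while keeping a strict lower Ricci bound. Theorem \ref{Domain} instead removes a whole subcomplex of codimension at least three, which may carry the global topology of $N$. When $N$ is a point, Theorem \ref{Main} is related to the realization of virtually nilpotent fundamental groups by Wei \cite{We} and Wilking \cite{Wi}; here the manifold $M$ is prescribed as well. We do not classify collapsible maps without the sphere factor. That problem includes deciding which simply connected manifolds have almost nonnegative Ricci curvature.
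\end{remark}

Let us outline the proofs. A small warped sphere acts on the Ricci curvature of its base as a weight \cite{Lo}. For Theorem \ref{Domain} we therefore work with weighted manifolds with convex boundary, and remove the cocores of the handles one at a time. A cocore usually ends on the boundary made in earlier steps, so the operation has to be repeatable. Two features allow this: the weight stays smooth up to the boundary, and each step increases the Bakry--\'Emery dimension by an arbitrarily small amount. The sphere is put in only once, at the end.

For Theorem \ref{Main}, we build a tower of bundles $E\to N$ which collapses and absorbs both $\pi_1(F_f)$ and the tangent bundle of $M$. Then $E$ is obtained from a copy of $M\times D^L$ by attaching handles of index at least $3$, and Theorem \ref{Domain} applies.

The paper is organized as follows.

In Section 1, we collect facts on homotopy fibers, handles and weights.

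In Section 2, we show that (\ref{Main}.3) is necessary.

In Section 3, we remove submanifolds and prove Theorem \ref{Domain}.

In Section 4, we build the tower and prove Theorem \ref{Main} and the corollaries.

\section{Preliminary}

\subsection{Homotopy Fibers and Handles}

For $x\in M$, identify $\pi_1(F_f)$ with the relative homotopy group $\Phi_x=\pi_2(f,x)$. Its elements are classes of pairs $\gamma:\partial D^2\to M$, $\sigma:D^2\to N$ with $\sigma|_{\partial D^2}=f\gamma$. There is an exact sequence
$$\pi_2(M)\to\pi_2(N)\to\Phi_x\xrightarrow{\ \partial\ }\pi_1(M)\to\pi_1(N).$$
Paths in $M$ transport these groups, so $\pi_1(M)$ acts on $\Phi_x$. The element $\partial\alpha$ acts as conjugation by $\alpha$. In particular $\ker\partial$ is central, which gives the reformulation of (\ref{Main}.3) stated above.

We shall use the following standard fact. If a space is obtained from a connected subspace by attaching cells of dimension at least $2$, then the relative $\pi_2$ is generated by the transports of the $2$-cells.

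\begin{lemma}\label{Factor}
Suppose that $F_f$ is connected, and let $\Phi'\subset\Phi=\pi_1(F_f)$ be a $\pi_1(M)$-invariant subgroup. Then $f$ factors as $M\to P\to N$, where $P\to N$ is a fibration with fiber $K(\Phi/\Phi',1)$, and the homotopy fiber of $M\to P$ is connected with fundamental group $\Phi'$.
\end{lemma}

\begin{proof}
Attach $2$-cells to $M$, mapped to $N$, representing the elements of $\Phi'$. Then attach cells of dimension at least $3$ to kill the relative homotopy groups over $N$ in degrees at least $3$. Convert the resulting map to a fibration, and use the exact sequence of the triple.
\end{proof}

\begin{lemma}\label{Handles}
Let $E$ be a closed manifold of dimension at least $6$. Let $M\subset E$ be a closed connected submanifold of codimension at least $4$, with $(E,M)$ $2$-connected. Then $E$ is obtained from a closed tubular neighborhood $W$ of $M$ by attaching handles of index at least $3$.
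\end{lemma}

\begin{proof}
Put $C=E\setminus\operatorname{int}W$. By general position, $\partial W\to W$ and $C\to E$ are isomorphisms on $\pi_i$ for $i\le2$. So $(C,\partial W)$ is $2$-connected. By \cite{Wa}, a compact $m$-dimensional cobordism which is $r$-connected relative to its incoming boundary, with $r\le m-4$, has a handle decomposition without handles of index at most $r$.
\end{proof}

\subsection{Weighted Ricci Curvature}

For a metric $g$, a smooth function $v$ and a number $a>0$, put
$$\Ric^a_v(g)=\Ric(g)+\Hess v-a^{-1}dv^2,\qquad \Delta_v=\Delta-\langle\nabla v,\nabla\cdot\rangle .$$
The next lemma is the time change formula \cite{St,HS}. It was used to absorb negative Ricci curvature in \cite{CMT}.

\begin{lemma}\label{Time}
Given $m$ and $0<a<a'$, there is $\lambda>0$ with the following property. On an $m$-manifold, let $\omega>0$ be smooth and put $u=\lambda^{-1}\log\omega$, $g'=e^{2u}g$ and $v'=v+(m-2)u$. Then
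$$\Ric^{a'}_{v'}(g')\ \ge\ \Ric^a_v(g)-\frac{\Delta_v\omega}{\lambda\omega}\,g .$$
\end{lemma}

\begin{proof}
The formulas for a conformal change give
$$\Ric(g')+\Hess_{g'}v'=\Ric(g)+\Hess_g v-(\Delta_vu)g-(m-2)du^2-2\,du\,dv .$$
Since $1/a'<1/a$, for large $\lambda$ we have
$$(m-2)du^2+2\,du\,dv+\frac{(dv+(m-2)du)^2}{a'}\le\frac{dv^2}{a}+\lambda|du|^2g .$$
Finally, $\Delta_vu+\lambda|du|^2=\Delta_v\omega/(\lambda\omega)$.
\end{proof}

\section{Short loops and the homotopy fiber}

In this section we show that $\pi_1(F_f)$ is generated by the short loops at a single point. This gives the following.

\begin{lemma}\label{Necessary}
Let $M_i$ be closed connected $n$-manifolds with $\Ric>K$, and let $f_i:M_i\to N^k$ be $\delta_i$-GHAs with $\delta_i\to0$. For large $i$, $F_{f_i}$ is connected, and $\pi_1(F_{f_i})$ is finitely generated and virtually nilpotent of rank at most $n-k$.
\end{lemma}

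\begin{proof}
Rescale $M_i$ and $N$ by factors tending slowly to infinity. We may then assume that $\Ric_{M_i}\ge-o(1)$, that still $\delta_i\to0$, and that $(M_i,x_i)\to(\R^k,0)$ for any $x_i$. We may also assume that the convexity radius of the target exceeds $10R_i$, where $R_i\to\infty$. Let $\epsilon<1$ be as in Theorem \ref{Margulis}.

\emph{Claim. For large $i$ and all $x\in M_i$, every loop at $x$ of length at most $10$ is homotopic in $B_{R_i}(x)$ to a product of loops at $x$ of length less than $\epsilon$.}

Suppose that loops $\gamma_i$ at $x_i$ violate this. Let $\pi_i$ be the universal covering of $B_{R_i}(x_i)$, with base point $\tilde x_i$. Closed balls about $\tilde x_i$ of radius less than $R_i$ are compact. So a subsequence of the covers converges to a complete geodesic space $Y$, and $\pi_i$ converges to a submetry $\pi:Y\to\R^k$.

The coordinate axes lift to lines in $Y$. The almost splitting theorem \cite{CC} is local, so these lines split off. On a product $\R\times Y'$, a $1$-Lipschitz function which agrees with the $\R$-coordinate on one line $\R\times\{y\}$ agrees with it everywhere. Applying this to each coordinate in turn, we get $Y=\R^k\times Z$, with $\pi$ the projection.

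Thus the orbits $\pi_i^{-1}(x_i)$ converge to the geodesic space $Z$. For large $i$, the points $\tilde x_i$ and $\gamma_i\tilde x_i$ are therefore joined by a chain of orbit points with steps less than $\epsilon$. This contradiction proves the claim.

Fix a large $i$ and drop the index. Since $f$ maps $B_R(x)$ into a convex ball, filling loops in that ball defines a homomorphism $\pi_1(B_R(x),x)\to\Phi_x$. Let $H_x\subset\Phi_x$ be generated by the loops of length less than $\epsilon$. By the claim, $H_x$ contains all loops of length at most $10$. Hence transport along a path of length at most $1$ from $x$ to $y$ takes $H_x$ into $H_y$. The same then holds for every path.

We show that $H_x=\Phi_x$. Let $(\gamma,\sigma)$ represent an element of $\Phi_x$, with $\gamma$ piecewise smooth. Triangulate $D^2$ so that $\sigma$ maps triangles to sets of diameter less than $1/2$, and $\gamma$ maps boundary edges to paths of length less than $1$. Extend $\gamma$ to the $1$-skeleton as follows. Send an interior vertex $p$ to a point whose $f$-image is $\delta$-close to $\sigma(p)$, and send interior edges to minimal geodesics. These geodesics have length less than $1$.

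On the $1$-skeleton, $f\gamma$ and $\sigma$ are $2$-close. After a homotopy rel $\partial D^2$ they agree there, and each triangle has image of diameter at most $10$. Our element is now a product of transports of the classes of the triangles. Each of these is the class of a loop of length less than $3$. So the element lies in $H_x$.

The same lifting argument, applied to an interval, shows that $f$ is onto on $\pi_1$. So $F_f$ is connected. Finally, $\Phi_x=H_x$ is a quotient of the group in Theorem \ref{Margulis}.
\end{proof}

\section{Removing submanifolds of codimension at least three}

Call $(W,g,v)$ \emph{$(K,a)$-admissible} if $W$ is compact and connected, $g$ and $v$ are smooth up to the boundary, $\Ric^a_v(g)>Kg$, and $\partial W$ is strictly convex or empty. No boundary condition is imposed on $v$.

A compact submanifold $Z\subset W$ is \emph{neat} if it is transverse to $\partial W$ and $\partial Z=Z\cap\partial W$. Its \emph{exterior} $W_Z$ is the complement of an open tubular neighborhood, with corners rounded. The following lemma is the main step of the paper.

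\begin{lemma}\label{Remove}
Let $(W,g,v)$ be $(K,a)$-admissible, and let $Z\subset W$ be neat of codimension $c\ge3$. For any $a'>a$ and $\delta>0$, the exterior $W_Z$ has a $(K,a')$-admissible structure for which the inclusion $W_Z\to W$ is homotopic to a $\delta$-GHA.
\end{lemma}

We first construct the model in the directions normal to $Z$.

\begin{lemma}\label{Model}
Let $p\ge2$ and $a,\theta>0$. There are $t_0<1/2$ and smooth functions $b>0$, $\hat v$, $w$ on $[t_0,\infty)$ such that, with $\hat g=dt^2+b(t)^2g_{S^p}$, the following hold.

(\ref{Model}.1) $b=t$ and $\hat v=0$ for $t\ge1$, and $w=t^{-1/2}$ for $t\ge1/2$.

(\ref{Model}.2) $\Ric^a_{\hat v}(\hat g)\ge-\theta\hat g$ for $t\in[1/2,1]$, and $\Ric^a_{\hat v}(\hat g)\ge0$ elsewhere.

(\ref{Model}.3) $0<w<3$ and $\Delta_{\hat v}w<0$ everywhere, and $\Delta_{\hat v}w\le-1/8$ for $t\in[1/2,1]$.

(\ref{Model}.4) $b'(t_0)<0$ and $w'(t_0)<0$.
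\end{lemma}

\begin{proof}
Given a smooth plane curve $(x(s),y(s))$, define $b,t,\hat v$ by
$$\dot b=xb,\qquad\dot t=b,\qquad\dot{\hat v}=-y,\qquad (b,t,\hat v)|_{s=0}=(1,1,0).$$
Then $db/dt=x$. The spherical and radial eigenvalues of $b^2\Ric^a_{\hat v}(\hat g)$ are
\begin{equation}\label{Eigen}
(p-1)(1-x^2)-xy-\dot x,\qquad xy-\frac{y^2}{a}-p\dot x-\dot y .
\end{equation}
At zero velocity both are positive on the connected open set
$$O=\Big\{0<x<1,\ \ 0<y<\min\Big(ax,\frac{(p-1)(1-x^2)}{x}\Big)\Big\}.$$
So both are positive along any compact path in $O$ that is traversed slowly enough. The closure of $O$ contains $(0,0)$ and $(1,0)$.

Choose $P\in O$ close to $(0,0)$. Start at a point with $x=-x(P)$ and move to $P$ with velocity $(1/2,-p)$. Along this segment the quantities (\ref{Eigen}) are close to $p-3/2$ and $p/2$, hence positive. Near $P$ they remain positive at the velocities $\kappa(1/2,-p)$, $0\le\kappa\le1$. So the curve can come smoothly to rest at $P$.

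Next move slowly in $O$ to a point $Q$ close to $(1,0)$. Shift $s$ so that the curve rests at $Q$ for $s\in[-3/2,-1/2]$. For $s\in[-1/2,0]$, move along the segment to $(1,0)$ with a fixed smooth time profile. Stay there for $s\ge0$.

As $Q\to(1,0)$, the functions $b,t,\hat v$ on $[-3/2,0]$ converge smoothly to $e^s,e^s,0$, which describe Euclidean space. Since $e^{-3/2}<1/2<e^{-1/2}$, we get (\ref{Model}.2) for $Q$ close to $(1,0)$. The assertions on $b$ and $\hat v$ in (\ref{Model}.1) and (\ref{Model}.4) hold by construction.

In Euclidean space, $\Delta t^{-1/2}=(\frac34-\frac p2)t^{-5/2}\le-\frac14t^{-5/2}$. So $w=t^{-1/2}$ satisfies (\ref{Model}.3) for $t\ge1/2$ when $Q$ is close to $(1,0)$. Put $\mu=b^pe^{-\hat v}$ and $G=-\mu w'$, so that $\Delta_{\hat v}w=-G'/\mu$. Extend $G$ smoothly to $[t_0,1/2]$ with $G>0$ and $G'>0$. Making $G$ very small except near $1/2$, we arrange $\int_{t_0}^{1/2}G/\mu\le1$. The corresponding extension of $w$ has the required properties.
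\end{proof}

\begin{proof}[Proof of Lemma \ref{Remove}]\quad

\emph{Step 1. Doubling.} We first make the boundary totally geodesic, as in Perelman's gluing \cite{Pe}; see \cite{RT} for weighted gluing. In a collar write $g=dt^2+g_t$, where $t$ is the distance to $\partial W$. Then $\partial_tg_t|_{t=0}=-2A$ with $A>0$.

Fix a smooth $\beta:[0,\infty)\to[0,1]$ with $\beta(0)=1$, $\beta'<0$ on $[0,1)$, and $\beta=0$ on $[1,\infty)$. Put $\chi(t)=-\int_t^\infty\beta(s/\tau)\,ds$, and replace $g_t$ by $g_t+2\chi A$. The tensor $\Ric^a_v$ changes by
$$-\chi''\big(A+(\operatorname{tr}A)\,dt^2\big)+O(|\chi|+|\chi'|)\ \ge\ \big(c_0\tau^{-1}|\beta'|-C\beta-C\tau\big)g ,$$
where $c_0,C>0$ do not depend on $\tau$. Wherever $\beta$ is bounded away from zero, so is $|\beta'|$. Hence $\Ric^a_v>K$ persists for small $\tau$.

Now $\partial_tg_t|_{t=0}=0$. Extend $g_t$ smoothly to negative $t$. Its odd part is $O(t^3)$, so it can be cut off near $t=0$ by a $C^2$-small change. The resulting metric is as $C^0$-close to the original one as we wish, and we call it $g$ again. It extends to a smooth, reflection-invariant metric on the double $DW$.

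After an isotopy, $Z$ is a product in a thin collar. Its double $DZ\subset DW$ is then a closed submanifold. Extend $v$ smoothly to $DW$ in any way; curvature inequalities will be needed only on $W$. If $\partial W$ is empty, take $DW=W$ and $DZ=Z$. Fix $K_1>K$ with $\Ric^a_v(g)\ge K_1g$ on $W$.

\emph{Step 2. Inserting the model.} Let $\lambda$ be given by Lemma \ref{Time}. Choose a small $\eta\in(0,1)$, and apply Lemma \ref{Model} with $p=c-1$ and $\theta<\eta/(32\lambda)$. Take a diffeomorphism $[t_0,\infty)\to[1/4,\infty)$ which is the identity on $[1/2,\infty)$. With it, regard $\hat g,\hat v,w$ as $O(c)$-invariant objects on $\Omega=\{\xi\in\R^c:|\xi|\ge1/4\}$. The tensor $\hat g-g_{\R^c}$ vanishes for $|\xi|\ge1$.

Let $r$ be the distance to $DZ$. For a small fixed $r_1$, identify $\{r\le2r_1\}$ with a normal disc bundle by the exponential map. For $\rho\ll r_1$, pull back $\rho^2(\hat g-g_{\R^c})$ to each normal fiber by $\xi\mapsto\xi/\rho$. Extend it to a symmetric tensor $k_\rho$ whose kernel contains the horizontal spaces of the normal connection. On $\{r\ge\rho/4\}$ put
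$$g_\rho=g+k_\rho,\qquad v_\rho=v+\hat v(r/\rho).$$
These agree with $g$ and $v$ for $r\ge\rho$.

Use Fermi coordinates at $z\in DZ$, dilated by $\rho^{-1}$. As $\rho\to0$,
\begin{equation}\label{Blowup}
\big(\rho^{-2}g_\rho,\ v_\rho-v(z)\big)\longrightarrow\big(g_{\R^d}+\hat g,\ \hat v\big),\qquad d=\dim Z,
\end{equation}
smoothly on compact subsets of $\R^d\times\Omega$, and uniformly in $z$. In particular $g_\rho$ is a metric for small $\rho$.

\emph{Step 3. Absorbing the error.} Let $\zeta(r)\in[0,1]$ be a cut-off function, equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$. Put
$$\omega=1+\eta\,\zeta(r)\,w(r/\rho)\in[1,1+3\eta].$$
Let $(g',v')$ be obtained from $(g_\rho,v_\rho)$ and $\omega$ by Lemma \ref{Time}. Then
$$\Ric^{a'}_{v'}(g')\ \ge\ T:=\Ric^a_{v_\rho}(g_\rho)-\frac{\Delta_{v_\rho}\omega}{\lambda\omega}\,g_\rho .$$
We estimate $T$ in three regions.

On $\{r\le\rho\}$, by (\ref{Blowup}), the least eigenvalue of $\rho^2T$ is at least
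$$\frac{\eta\,|\Delta_{\hat v}w|}{4\lambda}-\theta\,\mathbf 1_{[1/2,1]}-o(1),$$
evaluated at $r/\rho$. By (\ref{Model}.3) and the choice of $\theta$, this is bounded below by a positive constant. So $T\ge K_1g_\rho$ there for small $\rho$.

On $\{\rho\le r\le r_1\}$ we have $\omega=1+\eta\rho^{1/2}r^{-1/2}$. Since $\Delta_vr=p/r+O(1)$,
$$\Delta_vr^{-1/2}=r^{-5/2}\Big(\frac34-\frac p2+O(r)\Big)<0$$
if $r_1$ was chosen small. So $T\ge K_1g_\rho$ there too.

On $\{r\ge r_1\}$, $\omega\to1$ in $C^2$ as $\rho\to0$, so $T\ge(K_1-o(1))g_\rho$.

Moreover,
\begin{equation}\label{Bilip}
g_\rho\le g'\le(1+3\eta)^{2/\lambda}g_\rho .
\end{equation}
Taking first $\eta$ and then $\rho$ small, we get $\Ric^{a'}_{v'}(g')>Kg'$ on $W_\rho=W\cap\{r\ge\rho/4\}$.

\emph{Step 4. Distances.} We show that the inclusion $(W_\rho,g_\rho)\to(W,g)$ is an $o(1)$-GHA as $\rho\to0$. By (\ref{Bilip}), the inclusion of $(W_\rho,g')$ is then a $\delta/2$-GHA for small $\eta$ and $\rho$.

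Consider the radial map $W_\rho\to W$ which projects $\{r\le\rho\}$ to $Z$, maps the radii $[\rho,\sqrt\rho]$ affinely onto $[0,\sqrt\rho]$, and is the identity elsewhere. It moves points by at most $\rho$. It is also $(1+o(1))$-Lipschitz from $g_\rho$ to $g$. For $r\le\rho$ this follows from (\ref{Blowup}). For $\rho\le r\le\sqrt\rho$ it holds because $g$ is $(1+o(1))$-bi-Lipschitz to the connection metric of the normal bundle. Hence $d_g\le(1+o(1))d_{g_\rho}+2\rho$.

Conversely, fix a small $r_2>0$. Curves can be pushed off $Z$ with an arbitrarily small change of length. So on the compact set $W\cap\{r\ge r_2\}$ we have $d_{g_\rho}\le d_g+o(1)$ uniformly. Every point of $W_\rho$ is joined to this set by a radial path of $g_\rho$-length at most $r_2+O(\rho)$. Since $r_2$ is arbitrary, the assertion follows.

\emph{Step 5. Convexity.} The manifold $W_\rho$ has a new face in $\{r=\rho/4\}$ and an old face in $\partial W$. In the limit (\ref{Blowup}), $\rho^{-2}g'$ becomes
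$$(1+\eta w)^{2/\lambda}\big(g_{\R^d}+dt^2+b^2g_{S^p}\big).$$
By (\ref{Model}.4), the metric on the slices has negative definite $t$-derivative at $t_0$. So the new face is strictly convex for small $\rho$. Since $g'$ is reflection-invariant, the old face is totally geodesic and orthogonal to the new one.

Now fix $\rho$. Multiply $g'$ by $e^{-2\tau s}$, where $s$ is a smooth function equal to the distance to $\partial W$ near the old face. For small $\tau>0$ both faces are strictly convex, and the curvature inequality persists.

Extend the metric and the faces slightly past the corner. Let $t_1,t_2$ be the inward signed distances to the faces. The functions $s_j=t_j-t_j^2$ are strictly concave near the corner. Let $\vartheta$ be smooth, even and convex, with $\vartheta(x)=|x|$ outside a tiny interval. Near the corner, replace the domain by
$$\{s_1+s_2-\vartheta(s_1-s_2)\ge0\}.$$
Since $|\vartheta'|\le1$ and $\vartheta''\ge0$, this defining function is strictly concave and has nonzero differential. So the new domain has smooth, strictly convex boundary. It is an exterior of $Z$. The changes in this step affect distances as little as we wish, and the lemma follows.
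\end{proof}

We now exchange the weight for a sphere.

\begin{lemma}\label{Close}
Let $(W,g,v)$ be $(K,1)$-admissible, and let $q\ge2$. For every $\delta>0$, $\partial(W\times D^{q+1})$ has a metric with $\Ric>K$ for which the projection to $W$ is homotopic to a $\delta$-GHA.
\end{lemma}

\begin{proof}
The distance $t$ to $\partial W$ is concave on a thin collar. Let $\chi$ be a smooth, concave, nondecreasing function of $t$ which is constant outside this collar, with $\chi(0)=0$, $\chi'(0)=1$ and $\chi''(0)=-\Lambda$. If $\partial W$ is empty, take $\chi=1$. Then $\Hess\chi\le0$.

Put $\psi=e^{-2v/q}\chi$. Along $\partial W$,
$$e^{2v/q}\Hess\psi=\Hess t-\Lambda\,dt^2-\tfrac4q\,dv\,dt .$$
This is negative definite for large $\Lambda$, by strict convexity. So $\Hess\psi\le-c_0g$ near $\partial W$, for some $c_0>0$.

In the interior put $\varphi=\sqrt\psi$ and $V=-q\log\varphi=v-\frac q2\log\chi$. Using $(\alpha+\beta)^2\le2\alpha^2+2\beta^2$ and $q/2\ge1$, we get
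\begin{equation}\label{Warp}
\Ric(g)-q\,\frac{\Hess\varphi}{\varphi}=\Ric^q_V(g)\ \ge\ \Ric^{q/2}_v(g)-\frac q2\,\frac{\Hess\chi}{\chi}\ >\ Kg .
\end{equation}

The manifold $\partial(W\times D^{q+1})$, with corners rounded, is the hypersurface
$$\Sigma_\epsilon=\{(x,y)\in W\times\R^{q+1}:|y|^2=\epsilon^2\psi(x)\}.$$
Give it the metric induced from the product. Its second fundamental form is the restriction of
$$D^{-1}\big(2|dy|^2-\epsilon^2\Hess\psi\big),\qquad D^2=4\epsilon^2\psi+\epsilon^4|d\psi|^2 .$$

Over a thin collar $\{\psi\le\tau\}$, and for small $\epsilon$, all principal curvatures $\kappa_i$ are at least $c_0\epsilon^2/D$. At least $q\ge2$ of them equal $2/D$. Hence
$$\kappa_i\sum_{j\ne i}\kappa_j\ \ge\ \frac{2c_0}{4\psi+\epsilon^2|d\psi|^2}.$$
The ambient curvature is bounded. So the Gauss equation gives $\Ric>K$ over this collar, once $\tau$ and $\epsilon$ are small.

Fix such a $\tau$. Over $\{\psi\ge\tau\}$ the metric is the warped product
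$$(g+\epsilon^2d\varphi^2)+\epsilon^2\varphi^2g_{S^q}.$$
Its mixed Ricci terms vanish. As $\epsilon\to0$, its vertical Ricci curvature tends to $+\infty$, and its horizontal Ricci tensor tends to the left side of (\ref{Warp}). So $\Ric>K$ everywhere for small $\epsilon$.

The projection to $W$ is onto and $1$-Lipschitz. For any small fixed $\tau'$, the part of $\Sigma_\epsilon$ over $\{\psi\ge\tau'\}$ converges to $\{\psi\ge\tau'\}$. Every other point is within distance $O(\tau')+O(\epsilon)$ of that part. So the projection is a $\delta$-GHA for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Domain}]
Write $N=W_0\supset W_1\supset\dots\supset W_s=W$, where $W_j$ is $W_{j+1}$ with one handle attached. Up to isotopy, $W_{j+1}$ is the exterior of the cocore of this handle. The cocore is a neat disc whose codimension is the index of the handle.

Choose $0<a_0<\dots<a_s=1$. With weight $v=0$, $N$ is $(K,a_0)$-admissible. Applying Lemma \ref{Remove} $s$ times gives a $(K,1)$-admissible structure on $W$, for which the inclusion into $N$ is homotopic to an arbitrarily good GHA. Now apply Lemma \ref{Close}.
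\end{proof}

\section{Collapsing towers and applications}

\subsection{Towers}

A \emph{tower} over $N$ is a sequence of smooth fiber bundles $E_s\to\dots\to E_0=N$ in which each step $E_{j+1}\to E_j$ is of one of two types.

(P) The fiber is a closed connected manifold with $\Ric>0$, and the structure group is a compact group of isometries.

(T) The fiber is a torus $T^r$, and the structure group is $T^r\rtimes GL_r(\Z)$. The associated flat $\R^r$-bundle has finite holonomy on the fibers of the projection $\pi_j:E_j\to N$.

The next lemma uses the standard shrinking of fibers; compare \cite[Chapter 9]{Be} and \cite{Fu2}.

\begin{lemma}\label{TowerMetric}
The projection $E_s\to N$ of a tower is collapsible. Suppose $\Ric_N>K$. Then it is $K$-collapsible if all steps are of type (P). The same holds if $K<0$ and all the flat bundles have virtually unipotent holonomy.
\end{lemma}

\begin{proof}
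We find by induction constants $K_j$ and $C_j$ with the following property. For every $\delta>0$, $E_j$ has a metric with $\Ric>K_j$ for which $\pi_j$ is a Riemannian submersion with fibers of diameter less than $\delta$, and $|\nabla d\pi_j|\le C_j$. We may start with any $K_0$ such that $\Ric_N>K_0$. Let $g$ be such a metric on $E_j$.

For a step of type (P), take a connection metric and scale the fibers by $\epsilon\to0$. By \cite[9.70]{Be}, the horizontal Ricci tensor tends to $\Ric(g)$, the mixed terms tend to zero, and the vertical Ricci curvature tends to $+\infty$. The fibers are totally geodesic and the $A$-tensor tends to zero. So the second fundamental form of the map $E_{j+1}\to E_j$ tends to zero. We can take $K_{j+1}=K_j$ and $C_{j+1}=C_j+1$.

For a step of type (T), cover $N$ by finitely many balls $U$, and take a subordinate partition of unity $\phi_U$. Over $\pi_j^{-1}(U)$ the flat bundle has finite holonomy, hence a parallel inner product $h_U$. Put $h=\sum(\phi_U\circ\pi_j)h_U$. In a fixed finite family of local flat frames, the entries of $h$ are fixed smooth functions on $N$ composed with $\pi_j$. Their gradients and Hessians are therefore bounded in terms of $C_j$, independently of $\delta$.

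Choose a connection on the torus bundle of the local form $dz+\alpha$, where $\alpha$ is an $\R^r$-valued $1$-form on $E_j$. Give $E_{j+1}$ the metric
$$g+\epsilon^2h(dz+\alpha,dz+\alpha).$$
In the coordinates $z'=\epsilon z$, this converges locally smoothly to $g+h(dz',dz')$ as $\epsilon\to0$. The Ricci tensor of the limit differs from $\Ric(g)\oplus0$ by terms of size $O(|\Hess h|+|dh|^2)$. The second fundamental form of its projection to $E_j$ is $O(|dh|)$. This gives $C_{j+1}$, and $K_{j+1}=\min(K_j,0)-C'$ with $C'$ independent of $\delta$.

It remains to make $C'$ arbitrarily small when the holonomy is virtually unipotent. In that case the flat bundle has a flat filtration whose graded pieces have finite holonomy. Give these pieces parallel inner products. Over each $\pi_j^{-1}(U)$ the filtration has a parallel splitting. Patch these splittings with the functions $\phi_U\circ\pi_j$.

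Define $h$ by declaring this splitting orthogonal, and scaling the summands so that each is shorter than the next one in the filtration by a factor $\tau$. In suitably rescaled local flat frames, $h=S_\tau^{T}S_\tau$. Here $S_\tau$ is block unitriangular, and its off-diagonal entries are fixed functions of $\pi_j$ multiplied by positive powers of $\tau$. So $|dh|+|\Hess h|=O(\tau)$, independently of $\delta$. Choosing $K<K_0<0$ and then $\tau$ small at each step proves the last assertion.
\end{proof}

To handle the finite part of $\pi_1(F_f)$, we adapt Serre's argument for the topological Brauer group \cite{Gr}.

\begin{lemma}\label{Finite}
Let $Q$ be a finite group, and let $P\to B$ be a fibration with fiber $K(Q,1)$ over a closed manifold. For every $d$ there are a bundle $E\to B$ of type (P) and a $d$-connected map $E\to P$ over $B$.
\end{lemma}

\begin{proof}
Such fibrations are classified by a space $\mathcal B$ whose only nonzero homotopy groups are $\pi_1=\operatorname{Out}(Q)$ and $\pi_2=Z(Q)$, the center of $Q$.

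Put $R_\ell=\C[Q]\otimes\C^\ell$. Let $\mathcal N_\ell$ and $\mathcal C_\ell$ be the normalizer and the centralizer of $Q$ in $U(R_\ell)$, and put $H_\ell=\mathcal N_\ell/Q$. We have $\mathcal C_\ell=\prod_iU(\ell d_i)$, where the $d_i$ are the degrees of the irreducible representations of $Q$. Every automorphism of $Q$ is induced by a permutation of the basis of $\C[Q]$. So $H_\ell$ has identity component $\mathcal C_\ell/Z(Q)$ and component group $\operatorname{Out}(Q)$.

The fibration $BQ\to B\mathcal N_\ell\to BH_\ell$ is classified by a map $BH_\ell\to\mathcal B$. This map is an isomorphism on $\pi_1$. On universal covers, it classifies the central extension $\mathcal C_\ell\to\mathcal C_\ell/Z(Q)$. Its homotopy fiber is therefore $B\mathcal C_\ell$.

Form the telescope over $\ell=1!,2!,3!,\dots$, using tensor products with identity matrices. Tensoring with $\C^s$ multiplies the stable homotopy groups of the unitary group by $s$. So the map from the telescope to $\mathcal B$ has a simply connected homotopy fiber whose homotopy groups are rational vector spaces. The cohomology of $\mathcal B$ with coefficients in any local system of rational vector spaces vanishes in positive degrees. By obstruction theory, the map has a section up to homotopy. Since $B$ is compact, the classifying map of $P$ lifts to some $BH_\ell$. This gives a smooth principal $H_\ell$-bundle over $B$.

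Let $V$ be the Stiefel manifold of isometric embeddings $R_\ell\to\C^L$, with $L$ so large that $V$ is $\max(d,1)$-connected. Its normal homogeneous metric has $\Ric>0$, and $\mathcal N_\ell$ acts on it freely and isometrically. Let $E\to B$ be the associated bundle with fiber $V/Q$. The universal such bundle maps to $B\mathcal N_\ell$ over $BH_\ell$, with homotopy fiber $V$. Pulling back gives the map $E\to P$.
\end{proof}

\begin{lemma}\label{TowerTop}
Assume (\ref{Main}.3). There are a tower $E\to N$ with $\dim E\ge2\dim M+6$, and a $2$-connected map $f':M\to E$ lifting $f$ up to homotopy, such that $f'^*TE$ is stably isomorphic to $TM$. If $\pi_1(F_f)$ is finite, all steps are of type (P). If a finite index subgroup of $\pi_1(M)$ acts nilpotently on $\pi_1(F_f)$, all holonomies are virtually unipotent.
\end{lemma}

\begin{proof}
Let $c:M\to G$ classify the oriented bundle $TM\oplus\det TM\oplus\R^2$, where $G$ is a large Grassmannian of oriented planes. Then $G$ has $\Ric>0$, $\pi_1(G)=1$ and $\pi_2(G)=\Z/2$. Put $E_1=N\times G$ and $f_1=(f,c)$.

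The fibration sequence $F_{f_1}\to F_f\to G$ shows that $F_{f_1}$ is connected. It also shows that $\Phi=\pi_1(F_{f_1})$ is a central extension of $\pi_1(F_f)$ by a group of order at most $2$. Thus $\Phi$ inherits each of our hypotheses on $\pi_1(F_f)$.

In particular, $\Phi$ has a characteristic, torsion-free, nilpotent subgroup $\Gamma$ of finite index. The upper central series of $\Gamma$ gives characteristic subgroups
$$\Phi\supset\Gamma=Z_l\supset Z_{l-1}\supset\dots\supset Z_0=1,$$
and each $Z_i/Z_{i-1}$ is free abelian of finite rank.

Apply Lemma \ref{Factor} successively along this chain. The first fibration has fiber $K(\Phi/\Gamma,1)$. Replace it by the bundle of Lemma \ref{Finite}, with $d>\dim M+3$. The map from $M$ lifts to this bundle, and its homotopy fiber is still connected with fundamental group $\Gamma$.

Each later fibration has fiber $K(\Z^r,1)$. The inclusion of $T^r\rtimes GL_r(\Z)$ in the monoid of self-equivalences of $T^r$ is a weak equivalence. So each of these fibrations can be replaced by a smooth affine torus bundle.

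We check the holonomy condition in (T). The map $\pi_1(M)\to\pi_1(E_j)$ is onto, and the holonomy is induced by the action of $\pi_1(M)$ on $Z_i/Z_{i-1}$. A loop in a fiber of $E_j\to N$ comes from an element of $\pi_1(M)$ which is trivial in $\pi_1(N)=\pi_1(E_1)$. Such an element lies in $\partial\Phi$, so it acts as a conjugation in $\Phi$. Since $\Gamma$ acts trivially on $Z_i/Z_{i-1}$, the holonomy on the fiber is finite. The last two assertions of the lemma also follow: $\Gamma=1$ when $\Phi$ is finite, and a nilpotent action on $\Phi$ is unipotent on each $Z_i/Z_{i-1}$.

We arrive at a tower $E_s\to N$ and a lift $f_s:M\to E_s$ with simply connected homotopy fiber. So $f_s$ is $2$-connected. As it is an isomorphism on $\pi_1$, the line bundle $\det TM$ is pulled back from $E_s$. By the choice of $c$, $TM$ is then stably isomorphic to $f_s^*\zeta$ for some bundle $\zeta$ over $E_s$.

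Choose a bundle $\xi$ over $E_s$ of large rank, with a unit section, such that $\xi\oplus TE_s$ is stably isomorphic to $\zeta$. Let $E$ be its unit sphere bundle; this is a step of type (P). Then $TE$ is stably the pullback of $\zeta$. Let $f'$ be $f_s$ followed by the section.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Clearly (\ref{Main}.2) implies (\ref{Main}.1). Since $F_{f_q}=F_f\times S^q$, Lemma \ref{Necessary} shows that (\ref{Main}.1) implies (\ref{Main}.3).

Assume (\ref{Main}.3), and take $f':M\to E$ from Lemma \ref{TowerTop}. By general position we may assume that $f'$ is an embedding. Its normal bundle is stably trivial of rank $L>\dim M$, hence trivial. By Lemma \ref{Handles}, $E$ is obtained from $W=M\times D^L$ by attaching handles of index at least $3$. So far no metric on $N$ has been used.

By Lemma \ref{TowerMetric}, $E\to N$ is $K$-collapsible for some $K$. In the cases (\ref{Main}.4) and (\ref{Main}.5), this holds for the given $K$. Fix $\delta>0$, and choose a metric on $E$ with $\Ric>K$ for which $E\to N$ is a $\delta$-GHA.

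Let $q\ge L+2$. Theorem \ref{Domain} gives a metric with $\Ric>K$ on
$$\partial(W\times D^{q-L+1})=M\times S^q,$$
together with a $\delta$-GHA to $E$ homotopic to $f'\circ\mathrm{pr}_M$. Its composite with $E\to N$ is a $3\delta$-GHA homotopic to $f_q$. This proves (\ref{Main}.2) and the remaining assertions, with threshold $L+2$.\qed

\subsection{Proof of Corollary \ref{Nonneg}}

Suppose that $f_q$ is $K$-collapsible for every $K<0$. Then $M\times S^q$ has metrics of bounded diameter and almost nonnegative Ricci curvature. After rescaling, Theorem \ref{Margulis} shows that $\pi_1(M)$ is virtually nilpotent. Surjectivity follows from Theorem \ref{Main}.

For the converse, recall that the universal cover of $N$ splits as $\R^j\times N_0$ with $N_0$ compact \cite{CG}. So $\pi_2(N)$ is finitely generated. The group $\pi_1(N)$ acts on it through the finite component group of the isometry group of $N_0$.

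Now $\pi_1(F_f)$ is a central extension of a normal subgroup of $\pi_1(M)$ by a quotient of $\pi_2(N)$. Hence (\ref{Main}.3) holds. Choose a nilpotent subgroup of finite index in $\pi_1(M)$ which acts trivially on $\pi_2(N)$, and pass to its normal core. This subgroup acts nilpotently on both terms of the extension, hence on $\pi_1(F_f)$. So (\ref{Main}.5) applies for every $K<0$.\qed

\subsection{Proof of Corollary \ref{Spheres}}

Let $E\to N$ be the principal $T^b$-bundle whose Euler classes form a basis of $H^2(N;\Z)$; if $b=0$, take $E=N$. The boundary map $\pi_2(N)\to\pi_1(T^b)$ is an isomorphism, so $E$ is $2$-connected. By Lemma \ref{TowerMetric}, $E\to N$ is $K$-collapsible. By Lemma \ref{Handles}, Theorem \ref{Domain} applies to a disc $D^{k+b}\subset E$. Since
$$\partial(D^{k+b}\times D^{q+1})=S^{k+b+q},$$
we obtain (\ref{Spheres}.1).

Suppose that metrics on $S^n$ with a uniform lower Ricci bound converge to $N$. Then $n\ge k\ge6$. By the center of mass construction in $N$, the approximations can be taken continuous. Their homotopy fibers have fundamental group $\pi_2(N)\cong\Z^b$. Lemma \ref{Necessary} gives $b\le n-k$, which proves (\ref{Spheres}.2).\qed

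\end{document}
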